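\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{algo}[thm]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Contracting bisets below conformal dimension two]{Conjugacy and centralizers of contracting bisets\\ below conformal dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An expanding self-covering of a connected, locally connected compact space is encoded by a contracting biset. Bartholdi and Dudko solved the conjugacy and centralizer problems for expanding bisets that come from the sphere, and Nekrashevych asked whether topological conjugacy of expanding maps is decidable in general. We prove that it is decidable, and that centralizers are finite, whenever the conformal dimension is less than $2$. No surface or conformal structure is assumed, and the bound $2$ is sharp for finiteness.

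In particular, one can decide whether two hyperbolic rational maps with connected Julia sets are conjugate on their Julia sets. One can also decide whether two self-replicating contracting groups of dimension less than $2$ are conjugate in the automorphism group of their tree.

The proof attaches an intersection number to any isomorphism between finitely generated groups. A length--area inequality shows that lifting contracts this number.
\end{abstract}
\maketitle

\section{Introduction}
A covering $f\colon\J\to\J$ of a compact metric space is \emph{expanding} if it multiplies all small distances by at least a fixed factor $>1$. When $\J$ is connected and locally connected, a finite automaton determines $f$ up to conjugacy. This automaton describes the iterated monodromy group of $f$ and its biset~\cite{N05}. Nekrashevych asked in~\cite[\S1]{N13} whether topological conjugacy of expanding maps is algorithmically decidable.

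For branched coverings of the sphere, the corresponding problem is the subject of the series~\cite{BD2,BD3,BD4} by Bartholdi and Dudko. In~\cite{BD3} they compare expanding orbisphere bisets and compute their centralizers. Their method erases extra marked points, cuts the sphere into rational maps, and compares those by Thurston's rigidity theorem. Each step needs the sphere. Even for a rational map, the method says nothing about conjugacies of the Julia set that do not extend to the sphere.

This article proves a rigidity theorem that holds over arbitrary finitely generated groups, and derives algorithms from it. The role of ``no Thurston obstruction'' is played by the condition that the conformal dimension is less than $2$.

\subsection{Maps and bisets}
Throughout, a \emph{contracting biset} is a $G$-$G$-biset $B$, with $G$ finitely generated, that is left-free of finite degree $\ge2$, \emph{right-transitive}, and has a finite nucleus; see \S\ref{ss:nuclei}. In other terminology, $(G,B)$ is a self-replicating contracting group, not necessarily faithful. We write $Q(B)\in[1,\infty)$ for the Ahlfors regular conformal dimension of its limit space.

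A \emph{conjugacy} from a $G'$-$G'$-biset $B'$ to $B$ is a pair $(\phi,\beta)$, consisting of an isomorphism $\phi\colon G'\to G$ and a bijection $\beta\colon B'\to B$, such that $\beta(hbg)=\phi(h)\beta(b)\phi(g)$. Every $k\in G$ defines an \emph{inner} self-conjugacy of $B$, namely conjugation by $k$ on $G$ and on $B$. The \emph{centralizer} $Z(B)$ is the group of self-conjugacies modulo inner ones.

In algorithms, $B$ and $B'$ are either both faithful and given by finite automata, or both given by wreath recursions over finitely presented groups with specified solutions of the word problem.

\begin{mainthm}[= Theorem~\ref{thm:rigid} and Algorithm~\ref{algo:main}]\label{main:A}
Let $B,B'$ be contracting bisets with
\begin{equation}\label{eq:dual}
\frac1{Q(B)}+\frac1{Q(B')}>1.
\end{equation}
Then there are only finitely many conjugacies from $B'$ to $B$ up to inner ones, and there is an algorithm that lists them.

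In particular, among contracting bisets of conformal dimension $<2$ the conjugacy problem is decidable, and centralizers are finite and computable.
\end{mainthm}

The doubling map of the torus has dimension $2$ and infinite centralizer, so the finiteness statement is sharp.

The class $Q<2$ contains the bisets of all post-critically finite rational maps whose Julia set is not the sphere. It also contains all contracting bisets given by automata of polynomial activity, for which $Q=1$; see~\cite[\S6]{MNZ} for both facts. If $Q(B)=1$, then~\eqref{eq:dual} holds for every contracting $B'$.

\subsection{Expanding maps}
Below, an expanding map is specified by the automaton of its iterated monodromy group. Theorem~\ref{main:A} gives a positive answer to Nekrashevych's question below dimension $2$.

\begin{maincor}[= Corollary~\ref{cor:expanding}]\label{main:B}
Consider expanding self-coverings of connected, locally connected compact spaces of conformal dimension $<2$. Topological conjugacy of such maps is decidable, and only finitely many homeomorphisms commute with any one of them.
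\end{maincor}

By~\cite[Theorem~7.8]{N13}, the same algorithm decides conjugacy of their natural extensions, and isomorphism of the finitely presented groups $\mathcal V_f$ attached to them in that article.

A hyperbolic rational map with connected Julia set is conjugate, on its Julia set, to a post-critically finite one~\cite{McM}. We specify it by the biset of the latter.

\begin{maincor}[= Corollary~\ref{cor:rational}]\label{main:C}
It is decidable whether two hyperbolic rational maps with connected Julia sets are topologically conjugate on their Julia sets. The homeomorphisms of the Julia set that commute with such a map form a finite group.
\end{maincor}

\subsection{Cores}
Let $\Theta$ be an isomorphism between finitely generated groups, viewed as a biset on which both actions are free and transitive. A \emph{core} of $\Theta$ is a finite subset that is connected in the Cayley graphs of both actions and satisfies a non-degeneracy condition (Definition~\ref{def:core}). Cores always exist, and $\vol(\Theta)$ denotes the least size of one. All our results come from the following estimate.

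\begin{mainthm}[= Theorem~\ref{thm:lengtharea} and Corollary~\ref{cor:half}]\label{main:D}
Let $B,B'$ satisfy~\eqref{eq:dual}. There are computable constants $m,K$ such that, whenever $(B')^{\otimes m}\otimes\Theta\cong\Theta_1\otimes B^{\otimes m}$, we have
\[\vol(\Theta_1)\le\tfrac12\vol(\Theta)+K.\]
\end{mainthm}

Informally, a core lists the tiles of $B'$ that meet a given tile of $B$. If there are many of them, they form a large family of long strands crossing that tile. An admissible weight on the limit space of $B$ bounds the number of strands by their total length. An admissible weight on the limit space of $B'$ bounds how many strands pass through each small subtile. H\"older's inequality combines the two bounds, and this is the origin of~\eqref{eq:dual}.

\subsection{Groups acting on trees}
Theorem~\ref{main:D} does not require $\Theta_1=\Theta$. It therefore applies to isomorphisms that respect the action on the tree but not the self-similar structure.

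\begin{mainthm}[= Theorem~\ref{thm:trees} and Algorithm~\ref{algo:trees}]\label{main:E}
Let $B,B'$ be faithful contracting bisets of the same degree satisfying~\eqref{eq:dual}. It is decidable whether their groups $G,G'$ are conjugate by an isomorphism of rooted trees. If they are, the isomorphism may be taken finite-state, and $B^{\otimes k}$ is conjugate to $(B')^{\otimes k}$ for some $k\ge1$.

If $Q(B)<2$ and $G$ has trivial centralizer in the automorphism group of its tree, then every tree automorphism normalizing $G$ is finite-state.
\end{mainthm}

Thus, below dimension $2$, the action on the tree determines an iterate of the dynamics. For many weakly branch groups every abstract isomorphism is induced by a tree isomorphism~\cite{LN}. For those groups, Theorem~\ref{main:E} solves the isomorphism problem.

\subsection{Historical remarks}
Conjugacy of expanding maps was known to be decidable in a few settings with a strong structure theory. Williams classified one-sided shifts of finite type~\cite{W}. For expanding maps of tori, the problem is one about integer matrices~\cite{Gr}. On the sphere, Thurston's theorem~\cite{DH} led to the algorithms of~\cite{BBY,BD2,BD3}. For post-critically finite maps with Sierpi\'nski carpet Julia sets, Bonk, Lyubich and Merenkov proved that quasisymmetries are M\"obius maps and form a finite group~\cite{BLM}. Normalizers of several individual branch groups were computed by Bartholdi and Sidki~\cite{BS}.

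Our cores are modelled on Guirardel's core and intersection number for two actions on trees~\cite{Gu}, although no tree action enters their definition. Our weights are a form of combinatorial modulus. Its relation to conformal dimension is due to Keith--Kleiner and Carrasco Piaggio~\cite{C}, and was worked out for contracting groups in~\cite{MNZ,N26}. Proposition~\ref{prop:weights} is the easy direction of that relation; we prove it because we need it for unfaithful bisets too.

The threshold $2$ has appeared before. Ha\"issinsky and Pilgrim related it to Thurston obstructions~\cite{HP}, D.~Thurston characterized rational maps by a quadratic energy~\cite{T}, and Matte Bon, Nekrashevych and Zheng proved amenability below it~\cite{MNZ}. The new step here is to bound an intersection number by playing the weights of two bisets against each other.

We do not settle the conjugacy problem in dimension $\ge2$, and we make no claim of polynomial running time.

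\subsection{Notations}
We use the left-free conventions of~\cite{BD3}, so words are mirror images of those in~\cite{N05}. We abbreviate $B^{\otimes n}$ to $B^n$. For $T\subseteq B$ we put $T^n=\{b_1\otimes\dots\otimes b_n\mid b_i\in T\}$. For a subset $A$ of a group, $A^n$ is the set of products of $n$ elements of $A$.

A subset $Z$ of a right $G$-set is \emph{$A$-connected} if any two of its points are joined, inside $Z$, by a sequence of steps $z\mapsto za$ with $a\in A$. The same term is used for left actions. Objects attached to $B'$ carry a prime.

\section{Contracting bisets}
\subsection{Nuclei}\label{ss:nuclei}
Fix a basis $X$ of $B$, that is, a set of representatives of the left orbits. Then $X^n$ is a basis of $B^n$. For $v\in X^n$ and $g\in G$ we write
\[vg=(g@v)\,v^g,\qquad g@v\in G,\quad v^g\in X^n,\]
and call $g@v$ a \emph{section} of $g$. We have $g@(uw)=(g@w)@u$ and $(uw)^g=u^{g@w}w^g$. So $G$ acts on the rooted tree $X^*$, in which the parent of a word is obtained by deleting its first letter. The biset is \emph{faithful} if this action is.

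A \emph{nucleus} is a finite set $N\subseteq G$ such that every $g\in G$ satisfies $g@X^n\subseteq N$ for all large $n$. We do not ask that $N$ be minimal. We fix a nucleus that is symmetric, contains $1$ and is closed under sections. We shall use the following standard consequence of contraction~\cite[Proposition~2.11.5]{N05}:
\begin{equation}\label{eq:bounded}
\text{for every finite $T\subseteq B$ there is a finite $P\subseteq G$ with $T^n\subseteq PX^n$ for all $n$.}
\end{equation}

\subsection{Tiles}
The set $X^n$ need not be connected, so we thicken it. Fix a finite symmetric generating set $A_0\ni1$ of $G$.

\begin{lem}\label{lem:tiles}
There are a finite set $T$ with $X\subseteq T\subseteq B$, and a finite symmetric set $A$ with $A_0\subseteq A\subseteq G$, such that for all $n\ge1$:
\begin{enumerate}
\item[(T1)] $T^n$ is $A_0$-connected, and $aT^n\cap T^n\ne\emptyset$ for every $a\in A_0$;
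\item[(T2)] if $ba=gc$ with $b,c\in T^n$, $a\in A$ and $g\in G$, then $g\in A$.
\end{enumerate}
In particular $A@X^n\subseteq A$ and $T^n\subseteq AX^n$.
\end{lem}
\begin{proof}
Pick $x_0\in X$. By right-transitivity, $T=x_0A_0^k$ contains $X\cup A_0x_0$ for large $k$. This $T$ satisfies (T1) for $n=1$.

The set $T^{n+1}$ is the union of the connected sets $b\otimes T$ with $b\in T^n$. For $a\in A_0$, the set $ba\otimes T=b\otimes aT$ meets $b\otimes T$. So $T^{n+1}$ is connected if $T^n$ is. Moreover $aT^{n+1}\cap T^{n+1}\supseteq(aT\cap T)\otimes T^n$. This proves (T1).

Let $A$ be the set of all $g$ such that $b_0a_0=gc_0$ for some $n\ge0$, $b_0,c_0\in T^n$ and $a_0\in A_0$, where $T^0=\{1\}$. It is symmetric. It lies in $\bigcup_nP(A_0@X^n)P^{-1}$, with $P$ as in~\eqref{eq:bounded}, so it is finite. If $b_0a_0=ac_0$ and $ba=gc$, then $(b\otimes b_0)a_0=g(c\otimes c_0)$. This proves (T2). The last two claims follow from (T2) by taking $c\in X^n$.
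\end{proof}

An equality in $B\otimes B^{n-1}$ splits into an equality in each factor. Hence $A$ is the smallest superset of $A_0$ satisfying (T2) for $n=1$. In particular $T$ and $A$ are computable when $G$ has solvable word problem. We fix them from now on.

\subsection{Conformal dimension}
We recall the definitions from~\cite[\S\S2--3]{N26}. The \emph{limit space} $\J$ is the quotient of $X^\infty$ in which two sequences are identified if, for every $n$, their prefixes of length $n$ are related by an element of $N$. It depends only on the faithful quotient of $B$.

Let $\ell(\xi,\zeta)$ be the supremum of those $n$ for which $\xi,\zeta$ have representatives whose prefixes of length $n$ are so related. A metric $d$ is \emph{visual} if $d\asymp\lambda^\ell$ for some $\lambda<1$. The \emph{conformal dimension} $Q(B)$ is the infimum of the dimensions of Ahlfors regular metrics that are quasisymmetric to a visual one. We have $Q(B^k)=Q(B)$.

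Fix a visual metric $d$. There are constants $C\ge1$ and $r\ge1$ with the following properties. Let $u,u'$ be the prefixes of length $n$ of any two sequences, representing $\xi$ and $\zeta$. Then
\begin{enumerate}
\item[(V1)] if $u'=u^a$ for some $a\in A$, then $d(\xi,\zeta)\le C\lambda^n$;
\item[(V2)] if $d(\xi,\zeta)\le\lambda^n/C$, then $u'=u^k$ for some $k\in A^r$.
\end{enumerate}
Indeed, (V1) holds because $A@X^i\subseteq N$ for some $i$, and (V2) holds as soon as $N^3\subseteq A^r$ and $C$ is large.

\subsection{Weights}
A \emph{weight of level $m$} is a function $\rho\colon X^m\to[0,\infty)$. We extend it to $B^m$ by $\rho(gv)=\rho(v)$, and write $\rho(Z)=\sum_{b\in Z}\rho(b)$. Norms $\|\rho\|_p$ are taken over $X^m$.

\begin{defn}[Admissible weights]
The weight $\rho$ is \emph{admissible} if $\rho(Z)\ge1$ for every $A$-connected set $Z\subseteq N^2X^m$ that meets $X^m$ and satisfies $ZA\not\subseteq N^2X^m$.
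\end{defn}
This is a finite condition. Put $c=\#A\cdot\#(N^2)$; note that $c$ does not depend on $m$.

\begin{lem}\label{lem:count}
If $\rho$ is admissible and $Z\subseteq B^m$ is finite and $A$-connected, then
\[\#\{g\in G\mid Z\cap gT^m\ne\emptyset\}\le c\,(1+\rho(Z)).\]
\end{lem}
\begin{proof}
Let $F=\{g\mid Z\cap gX^m\ne\emptyset\}$. Since $T^m\subseteq AX^m$, the set to be counted lies in $FA$. So it suffices to show $\#F\le\#(N^2)(1+\rho(Z))$. This is clear if $Z\subseteq gN^2X^m$ for some $g$.

Otherwise, for $g\in F$, let $Z_g$ be a component of $Z\cap gN^2X^m$ that meets $gX^m$. As $Z$ is connected, $Z_g$ has a neighbour outside $gN^2X^m$. Therefore $\rho(Z_g)\ge1$. Each point of $Z$ lies in at most $\#(N^2)$ of the sets $Z_g$, so $\#F\le\#(N^2)\rho(Z)$.
\end{proof}

\begin{prop}\label{prop:weights}
If $p>Q(B)$, then there are admissible weights $\rho_m$ of all large levels $m$, with $\|\rho_m\|_p\to0$.
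\end{prop}
\begin{proof}
Let $d_*$ be a metric quasisymmetric to $d$ and Ahlfors regular of dimension $p_0<p$. For $v\in X^m$ choose a point $z_v\in\J$ represented by a sequence that starts with $v$. Let $U_v$ be the closed $d$-ball of radius $C\lambda^m$ about $z_v$, and let $r_v$ be its $d_*$-diameter. By (V1),
\begin{equation}\label{eq:step}
d_*(z_v,z_{v^a})\le r_v\qquad\text{for all }a\in A.
\end{equation}

By quasisymmetry there is $\kappa\ge1$ such that $d(z,\xi)\le d(z,\zeta)$ implies $d_*(z,\xi)\le\kappa d_*(z,\zeta)$. Hence $U_v$ contains the open $d_*$-ball of radius $r_v/2\kappa$ about $z_v$. By (V2), applied at level $m-i$ for a fixed $i$, the sets $U_v$ overlap with multiplicity bounded independently of $m$. Ahlfors regularity then bounds $\sum_vr_v^{p_0}$ independently of $m$. Since $\max_vr_v\to0$, we get $\sum_vr_v^p\to0$.

Choose $j$ so that all sections at level $j$ of elements of $A^{(2r+1)\#N}$ lie in $N$. Choose $\varepsilon>0$ so that $d_*<\varepsilon$ implies $d\le\lambda^j/C$. For $m\ge j$ put $\rho_m(v)=r_v/\varepsilon$. It remains to show that $\rho_m$ is admissible.

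Let $Z$ be $A$-connected, meet $X^m$, and satisfy $\rho_m(Z)<1$. Given $b\in ZA$, we must prove $b\in N^2X^m$. Choose a path $b_0,\dots,b_l=b$ with $b_0\in X^m$ and $b_{i+1}=b_ia_i$, $a_i\in A$, such that $b_0,\dots,b_{l-1}$ are distinct points of $Z$. Write
\[b_i=g_iv_i,\qquad v_i=u_iw_i,\qquad u_i\in X^j,\quad w_i\in X^{m-j},\quad g_0=1.\]
By~\eqref{eq:step} we have $d_*(z_{v_0},z_{v_i})<\varepsilon$ for all $i$. By (V2) there are $k_i\in A^r$, with $k_0=1$, such that $u_0k_i=n_iu_i$ for some $n_i\in G$. The choice of $j$ gives $n_i\in N$.

Put $\bar a_i=a_i@w_i\in A$, so that $u_i\bar a_i=g_i^{-1}g_{i+1}u_{i+1}$. Then $e_i=k_i\bar a_ik_{i+1}^{-1}$ lies in $A^{2r+1}$ and satisfies
\[u_0e_i=h_iu_0,\qquad\text{where }h_i=n_ig_i^{-1}g_{i+1}n_{i+1}^{-1}.\]
A word of length at most $\#N$ in the $h_i^{\pm1}$ is the section at $u_0$ of the same word in the $e_i^{\pm1}$, so it lies in $N$. Thus the ball of radius $\#N$ in $H=\langle h_0,\dots,h_{l-1}\rangle$ has at most $\#N$ elements. Two consecutive balls of radius at most $\#N$ must then coincide, so $H\subseteq N$. Finally $g_l=h_0\cdots h_{l-1}n_l\in N^2$.
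\end{proof}

\section{Cores}
In this section $B,B'$ are contracting bisets of the same degree over $G,G'$, each equipped with the data of the previous section.

\subsection{Principal bisets}
A $G'$-$G$-biset $\Theta$ is \emph{principal} if both actions are free and transitive. Each $t\in\Theta$ then defines an isomorphism $\phi_t\colon G'\to G$ by $g't=t\phi_t(g')$, and $\phi_t$ determines $\Theta$ up to isomorphism.

\begin{defn}[Cores]\label{def:core}
A finite set $S\subseteq\Theta$ is a \emph{core} if
\begin{enumerate}
\item[(C1)] $S$ is $A$-connected on the right and $A'$-connected on the left;
\item[(C2)] $Sa\cap S\ne\emptyset$ for all $a\in A_0$, and $a'S\cap S\ne\emptyset$ for all $a'\in A_0'$.
\end{enumerate}
We write $\vol(\Theta)$ for the least cardinality of a core.
\end{defn}

\begin{lem}\label{lem:exist}
Every finite set $E\subseteq\Theta$ is contained in a core.
\end{lem}
\begin{proof}
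Pick $t\in\Theta$. Choose $i\ge1$ so that $L=(A_0')^it$ contains $E\cup tA_0$. Then choose $k$ so that $L\subseteq tA_0^k$, and put $S=LA_0^k$. Condition (C2) holds because $S$ contains $tA_0$ and $A_0't$.

For $l\in L$, the set $lA_0^k$ is connected on the right, and it meets the connected subset $tA_0^k$ of $S$ at $l$. So $S$ is connected on the right.

For $g\in A_0^k$, the set $Lg$ is connected on the left. For $a\in A_0$, the sets $Lag$ and $Lg$ share the point $tag$. By induction on the length of $g$, every $Lg$ is joined to $L$ inside $S$. So $S$ is connected on the left.
\end{proof}

\begin{lem}\label{lem:small}
Let $S$ be a core with $\#S\le M$, and let $t\in S$. Then
\[S\subseteq tA^M,\qquad\phi_t(A_0')\subseteq A^{2M},\qquad A_0\subseteq\phi_t\big((A')^{2M}\big).\]
\end{lem}
\begin{proof}
By (C1), $S$ lies in both $tA^M$ and $(A')^Mt$. Given $a'\in A_0'$, condition (C2) provides $g_1,g_2\in A^M$ with $a'tg_1=tg_2$. Thus $\phi_t(a')=g_2g_1^{-1}$. The last inclusion is proved in the same way.
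\end{proof}

\subsection{Lifts}
A \emph{lift of level $m$} of $\Theta$ is a principal biset $\Theta_1$ together with an isomorphism of $G'$-$G$-bisets
\[(B')^m\otimes\Theta\cong\Theta_1\otimes B^m.\]
We identify the two sides and call the result $\Omega$. For fixed $s\in\Theta_1$, the map $b\mapsto s\otimes b$ is a bijection $B^m\to\Omega$. For fixed $t\in\Theta$, the map $b'\mapsto b'\otimes t$ is a bijection $(B')^m\to\Omega$. The left orbits of $\Omega$ are the sets $\Theta_1\otimes v$ with $v\in X^m$.

The \emph{lift} of a finite set $S\subseteq\Theta$ is the finite set
\[S^*=\{s\in\Theta_1\mid ((T')^m\otimes S)\cap(s\otimes T^m)\ne\emptyset\}.\]

These notions are symmetric in $B$ and $B'$. Indeed, let $\Theta^\vee$ denote the inverse $G$-$G'$-biset. Tensoring with $\Theta_1^\vee$ on the left and $\Theta^\vee$ on the right gives $B^m\otimes\Theta^\vee\cong\Theta_1^\vee\otimes(B')^m$. Here $b\otimes t^\vee=s^\vee\otimes b'$ if and only if $b'\otimes t=s\otimes b$. So $(S^\vee)^*=(S^*)^\vee$.

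\begin{lem}\label{lem:lift}
If $S$ is a core, then $W=(T')^m\otimes S$ is $A$-connected on the right, and $S^*$ is a core.
\end{lem}
\begin{proof}
Each set $b'\otimes S$ is $A$-connected. For $a'\in A_0'$, the set $b'a'\otimes S=b'\otimes a'S$ meets $b'\otimes S$ by (C2). As $(T')^m$ is $A_0'$-connected, $W$ is $A$-connected.

The sets $s\otimes T^m$ with $s\in S^*$ cover $W$, and each of them meets $W$. If $w\in s\otimes T^m$ and $wa\in sg\otimes T^m$ with $a\in A$, then $g\in A$ by (T2). This includes the case $a=1$. Hence $S^*$ is $A$-connected on the right.

Let $a\in A_0$. By (T1) there is $b\in T^m$ with $ab\in T^m$. Pick $t\in S$. The set $(X')^m\otimes t\subseteq W$ meets every left orbit of $\Omega$, so $s\otimes ab\in W$ for some $s\in\Theta_1$. Since $s\otimes ab=sa\otimes b$, both $s$ and $sa$ lie in $S^*$.

The conditions on the left follow by symmetry.
\end{proof}

\subsection{The length--area inequality}
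For weights $\rho,\rho'$ of level $m$ on $B,B'$, put
\[\langle\rho,\rho'\rangle=\max_\pi\sum_{v\in X^m}\rho(v)\rho'(\pi(v)),\]
where $\pi$ ranges over the bijections $X^m\to(X')^m$.

\begin{thm}\label{thm:lengtharea}
Let $\rho,\rho'$ be admissible weights of level $m$. For every principal biset $\Theta$, every lift of level $m$, and every core $S\subseteq\Theta$, we have
\[\#S^*\le c+cc'\|\rho\|_1+cc'\langle\rho,\rho'\rangle\,\#S.\]
\end{thm}
\begin{proof}
Let $W=(T')^m\otimes S$. For $v\in X^m$ put
\[\delta(v)=\#\{s\in\Theta_1\mid s\otimes v\in W\}.\]
Fix $s_0\in\Theta_1$, and identify $\Omega$ with $B^m$ by $s_0\otimes b\leftrightarrow b$. This identification respects the right action, and carries $s_0g\otimes T^m$ to $gT^m$. The set $W$ is $A$-connected by Lemma~\ref{lem:lift}. So Lemma~\ref{lem:count} for $B$ gives
\begin{equation}\label{eq:first}
\#S^*\le c\,(1+\rho(W))=c\Big(1+\sum_{v\in X^m}\rho(v)\delta(v)\Big).
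\end{equation}

We next bound $\delta(v)$ using $B'$. For $t\in\Theta$ let $y_v(t)\in(B')^m$ be the unique element with
\[y_v(t)\otimes t=s_0\otimes v.\]
Then $y_v(a't)a'=y_v(t)$ for $a'\in G'$. Since $S$ is $A'$-connected on the left, $y_v(S)$ is $A'$-connected on the right.

Write $s=(g')^{-1}s_0$ with $g'\in G'$. Then $s\otimes v=(g')^{-1}y_v(t)\otimes t$ for every $t$. So $s\otimes v\in W$ if and only if $y_v(S)$ meets $g'(T')^m$. Lemma~\ref{lem:count} for $B'$ gives
\begin{equation}\label{eq:second}
\delta(v)\le c'\Big(1+\sum_{t\in S}\rho'(y_v(t))\Big).
\end{equation}

For fixed $t$, the elements $s_0\otimes v$ represent each left orbit of $\Omega$ once. Hence the elements $y_v(t)$ represent each left orbit of $(B')^m$ once. It follows that
\[\sum_{v\in X^m}\rho(v)\rho'(y_v(t))\le\langle\rho,\rho'\rangle\qquad\text{for every }t.\]
Substituting~\eqref{eq:second} into~\eqref{eq:first} completes the proof.
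\end{proof}

\begin{defn}[Certificates]
A \emph{certificate} for $(B,B')$ is a pair of rational-valued admissible weights $\rho,\rho'$, of a common level $m$, with $cc'\langle\rho,\rho'\rangle<\frac12$. Its \emph{constants} are
\[K=c+cc'\|\rho\|_1,\qquad M=\lfloor2K\rfloor+1.\]
\end{defn}

\begin{cor}\label{cor:half}
If~\eqref{eq:dual} holds, then a certificate exists. Given a certificate, every core $S$ and every lift of level $m$ satisfy
\[\#S^*\le\tfrac12\#S+K.\]
Consequently, all sufficiently high iterated lifts of $S$, by lifts of level $m$, are cores with at most $M$ elements.
\end{cor}
\begin{proof}
Choose $p>Q(B)$ and $q>Q(B')$ with $1/p+1/q=1$. By H\"older's inequality, $\langle\rho,\rho'\rangle\le\|\rho\|_p\|\rho'\|_q$. Proposition~\ref{prop:weights} makes this arbitrarily small, while $c,c'$ stay fixed. Increasing the weights slightly makes them rational and keeps them admissible.

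The inequality is Theorem~\ref{thm:lengtharea}. By Lemma~\ref{lem:lift} it can be iterated, and the $j$th lift has at most $2K+2^{-j}\#S$ elements.
\end{proof}

\section{Rigidity}
\subsection{Towers and conjugacies}\label{ss:towers}
A \emph{tower} is a sequence of principal bisets $(\Theta_n)_{n\ge0}$ together with isomorphisms $B'\otimes\Theta_n\cong\Theta_{n+1}\otimes B$. Composing these makes $\Theta_{n+m}$ a lift of level $m$ of $\Theta_n$. For $t\in\Theta_0$ and $v\in(X')^n$ write
\[v\otimes t=t_v\otimes v^t,\qquad t_v\in\Theta_n,\quad v^t\in X^n.\]
The map $v\mapsto v^t$ is an isomorphism of rooted trees $(X')^*\to X^*$. It conjugates the action of $G'$ to that of $G$, through $\phi_t$.

A conjugacy $(\phi,\beta)$ gives a constant tower. Namely, take $\Theta=G$ with actions $g'\cdot t\cdot g=\phi(g')tg$, and identify $b'\otimes t$ with $\beta(b')t\in B=\Theta\otimes B$. Conversely, an isomorphism $B'\otimes\Theta\cong\Theta\otimes B$ and a point $t\in\Theta$ define a conjugacy $(\phi_t,\beta_t)$ by
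\[b'\otimes t=t\otimes\beta_t(b').\]
Changing $t$ composes this conjugacy with an inner one.

In the constant tower of a conjugacy, the set $\{t_v\mid v\in(X')^*\}$ is finite for every $t$. Indeed, apply~\eqref{eq:bounded} to $\beta(X')$: for $v$ of length $n$ we get $t_v\in P\,(t@X^n)$, with $t$ viewed in $G$. So the tree isomorphism $v\mapsto v^t$ is finite-state.

\begin{thm}\label{thm:rigid}
Suppose that $(B,B')$ has a certificate, with constant $M$. Every conjugacy from $B'$ to $B$ can be composed with an inner one so that
\begin{equation}\label{eq:normal}
\phi(A_0')\subseteq A^{2M},\qquad A_0\subseteq\phi\big((A')^{2M}\big),\qquad\beta(X')\subseteq A^MX.
\end{equation}
In particular, there are finitely many conjugacies up to inner ones, and $Z(B)$ is finite if $Q(B)<2$.
\end{thm}
\begin{proof}
Let $\Theta$ be the constant tower of the conjugacy, and pick $t_0\in\Theta$. The sets $E_n=\{(t_0)_v\mid v\in(X')^n\}$ all lie in one finite set, and each determines the next. So the sequence $(E_n)$ is eventually periodic. The union $E$ over one period is finite, non-empty, and satisfies
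\[E=\{s_x\mid s\in E,\ x\in X'\}.\]

By Lemma~\ref{lem:exist}, $E$ lies in a core. If $E\subseteq S$, then $E\subseteq S^*$, because $S^*$ contains $s_v$ for all $s\in S$ and $v\in(X')^m$. By Corollary~\ref{cor:half}, $E$ therefore lies in a core with at most $M$ elements.

Take $t\in E$. By Lemma~\ref{lem:small}, $\phi_t$ satisfies the first two conditions of~\eqref{eq:normal}. For $x\in X'$ we have $t_x\in E\subseteq tA^M$, so $\beta_t(x)\in A^MX$.

A conjugacy is determined by the restrictions of $\phi$ to $A_0'$ and of $\beta$ to $X'$. So only finitely many satisfy~\eqref{eq:normal}.
\end{proof}

\subsection{Expanding maps}
Let $f\colon\J\to\J$ be an expanding self-covering, of degree $\ge2$, of a connected, locally connected compact space. Fix a basepoint $*$. Let $B(f)$ be the biset of paths from $*$ to points of $f^{-1}(*)$, taken over the iterated monodromy group.

This biset is faithful, has a finite nucleus, and its limit dynamical system is $f$; see~\cite{N13} and~\cite[\S2]{N26}. It is right-transitive, because a path between two points of $f^{-1}(*)$ is the lift of a loop. The group is finitely generated, because the monodromy factors through the nerve of a finite cover by small connected open sets. The conformal dimension of $f$ is $Q(B(f))$.

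By~\cite[Theorem~7.8]{N13}, two such maps are topologically conjugate if and only if their bisets are conjugate.

\begin{cor}\label{cor:expanding}
If $Q(B(f))<2$, then finitely many homeomorphisms of $\J$ commute with $f$. Topological conjugacy of such maps is decidable.
\end{cor}
\begin{proof}
The second claim follows from the theorem just quoted and Algorithm~\ref{algo:main} below.

A homeomorphism $h$ commuting with $f$, together with a path $\gamma$ from $*$ to $h(*)$, induces a self-conjugacy of $B(f)$. Changing $\gamma$ changes it by an arbitrary inner one. This gives a homomorphism to the finite group $Z(B(f))$.

If $h$ lies in the kernel, choose $\gamma$ so that the self-conjugacy is the identity. Then for every $z\in f^{-n}(*)$, the point $h(z)$ is the endpoint of the $f^n$-lift of $\gamma$ that starts at $z$. As $n\to\infty$ these lifts shrink uniformly, and the sets $f^{-n}(*)$ become dense. So $h$ is the identity.
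\end{proof}

\begin{cor}\label{cor:rational}
Corollary~\ref{cor:expanding} applies to the restriction of every hyperbolic rational map with connected Julia set to that Julia set.
\end{cor}
\begin{proof}
We may assume that $f$ is post-critically finite, with post-critical set $P_f$. Its Julia set $J$ is locally connected, and $f|_J$ is an expanding covering. The spherical metric on $J$ is Ahlfors regular of dimension $<2$, and is quasisymmetric to the visual metrics~\cite[\S6]{MNZ}.

Each Fatou component is a disk containing at most one point of $P_f$, so every loop in the complement of $P_f$ can be pushed into $J$. Hence $B(f|_J)$ is the faithful quotient of the orbisphere biset of $f$. The latter is contracting~\cite{BD4}, so closing its generators under sections gives a finite automaton for $B(f|_J)$.
\end{proof}

\subsection{Groups acting on trees}
Suppose now that $B,B'$ are faithful. We compose maps from left to right, and identify $x\in X$ with the map $w\mapsto wx$ of $X^*$. Then $B=GX$ is a set of maps, and so is $B'$. A tree isomorphism $\alpha\colon(X')^*\to X^*$ has sections $\alpha@x$, defined by $x\alpha=(\alpha@x)x^\alpha$.

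\begin{lem}\label{lem:tower}
If $G'\alpha=\alpha G$, then all sections of $\alpha$ at level $n$ lie in a single coset $\Theta_n=G'\alpha_n=\alpha_nG$, and these cosets form a tower.
\end{lem}
\begin{proof}
By induction it suffices to treat level $1$. Fix $y\in X'$, and put $\alpha_1=\alpha@y$ and $x=y^\alpha$. By right-transitivity of both bisets,
\[B'\alpha=yG'\alpha=y\alpha G=\alpha_1xG=\alpha_1B.\]
Compare on both sides the maps whose image consists of the words ending in $x$. This gives $G'\alpha_1=\alpha_1G$. The other last letters show that the remaining sections of $\alpha$ lie in $\alpha_1G$.

Composition of maps identifies $B'\otimes\Theta_0$ with $B'\alpha$, and $\Theta_1\otimes B$ with $\alpha_1B$. The displayed equality is thus the required isomorphism.
\end{proof}

\begin{thm}\label{thm:trees}
Let $B,B'$ be faithful, with a certificate of constant $M$, and put $R=(\#A^{2M})^{\#A_0'}$. The following are equivalent:
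\begin{enumerate}
\item $G'$ and $G$ are conjugate by a tree isomorphism;
\item for some $1\le k\le R$, there is a conjugacy from $(B')^k$ to $B^k$ whose map on the levels divisible by $k$ extends to a tree isomorphism $(X')^*\to X^*$.
\end{enumerate}
The isomorphism in \textup{(2)} is finite-state and conjugates $G'$ to $G$.

If $B'=B$ and $G$ has trivial centralizer in $\operatorname{Aut}(X^*)$, then every element of its normalizer is finite-state.
\end{thm}
\begin{proof}
Assume (2). By \S\ref{ss:towers}, the extension conjugates $G'$ to $G$ on the levels divisible by $k$, hence on all levels. It has finitely many sections at those levels, hence finitely many in all. This gives (1).

Assume (1), and let $(\Theta_n)$ be the tower of Lemma~\ref{lem:tower}. Apply Corollary~\ref{cor:half} to each residue class of $n$ modulo $m$. We get $\vol(\Theta_n)\le M$ for all large $n$. By Lemma~\ref{lem:small}, these $\Theta_n$ fall into at most $R$ isomorphism classes. So $\Theta_n\cong\Theta_{n+k}$ for some $n$ and some $1\le k\le R$.

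Repeating the segment $\Theta_n,\dots,\Theta_{n+k}$ gives a tower of period $k$. Its composite isomorphism $(B')^k\otimes\Theta_n\cong\Theta_n\otimes B^k$ defines a conjugacy. The tree isomorphism given by a point of $\Theta_n$ in this periodic tower is the extension required in (2).

For the last claim, let $\alpha$ normalize $G$. An element of the normalizer is now determined by the automorphism it induces on $G$. So $\Theta_n\cong\Theta_{n+k}$ forces $\Theta_n=\Theta_{n+k}$ as sets of maps. Every element of $\Theta_n$ is then induced by a self-conjugacy of $B^k$, and is finite-state. All sections of $\alpha$ at level $n$ lie in $\Theta_n$, so $\alpha$ is finite-state.
\end{proof}

\section{Algorithmic questions}
For both kinds of input the word problem is solvable, so equality in $B^n$ is decidable. For automata we take $A_0$ to consist of the states, their inverses and $1$, so that $A_0$ is closed under sections. The same applies to $A_0'$.

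\subsection{Conjugacy and centralizer problems}
\begin{algo}\label{algo:main}
\textsc{Given} contracting bisets $B,B'$ satisfying~\eqref{eq:dual},\\
\textsc{List} the conjugacies from $B'$ to $B$ up to inner ones, \textsc{as follows:}
\begin{enumerate}
\item If the degrees differ, return the empty list.
\item Search for a finite symmetric set $N\supseteq A_0$, closed under sections, and an integer $k$ with $N^2@X^k\subseteq N$. Compute $T$ and $A$ as in Lemma~\ref{lem:tiles}. Do the same for $B'$.
\item Enumerate pairs of rational weights of all levels until a certificate is found. Compute $M$.
\item Enumerate the maps $\phi\colon A_0'\to A^{2M}$ and $\beta\colon X'\to A^MX$. Keep those that extend to a conjugacy satisfying~\eqref{eq:normal}.
\item Remove repetitions up to inner conjugacies, and return the list.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{main:A}]
A set $N$ as in Step~(2) satisfies $N^{2j}@X^k\subseteq N^j$ for all $j$, so it is a nucleus. Such a set exists: add to any nucleus all sections of $A_0$. Step~(3) halts by Corollary~\ref{cor:half}. By Theorem~\ref{thm:rigid}, Step~(4) misses no class. It remains to show that Steps~(4) and~(5) are effective.

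\emph{Step (4), finitely presented groups.} Check that $\phi$ respects the relators of $G'$, and that some map $A_0\to(A')^{2M}$ respects the relators of $G$ and is inverse to $\phi$. Then check that $\beta$ maps $X'$ bijectively onto a basis of $B$, and that
\begin{equation}\label{eq:test}
\beta(x)\phi(a')=\phi(a'@x)\beta(x^{a'})\qquad\text{for all }x\in X',\ a'\in A_0'.
\end{equation}
These conditions say precisely that $g'x\mapsto\phi(g')\beta(x)$ is a conjugacy satisfying~\eqref{eq:normal}.

\emph{Step (4), automata.} Here no presentation is available. However, $a'@x\in A_0'$, so~\eqref{eq:test} makes sense for a map $\phi$ defined only on $A_0'$. Check it, and check that $\beta$ maps $X'$ bijectively onto a basis. By induction on $n$, the element $\phi(a')$ then acts on the basis $\beta(X')^n$ of $B^n$ exactly as $a'$ acts on $(X')^n$. Both groups are faithful, so $\phi$ extends to an injective homomorphism. It remains to check $A_0\subseteq\phi((A')^{2M})$, which is a finite test and gives surjectivity.

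\emph{Step (5).} We must decide whether a self-conjugacy $(\phi,\beta)$ of $B$ is inner. Fix $x\in X$, and write $\beta(x)^{\otimes n}=p_nv_n$ with $p_n\in G$ and $v_n\in X^n$. We have $p_{n+1}=p_1(p_n@v_1)$, and the $p_n$ lie in a finite set by~\eqref{eq:bounded}. So the set $P$ of all $p_n$ is computable.

If $\beta(b)=kbk^{-1}$ for all $b$, then $p_nv_nk=kx^{\otimes n}$, so $k=p_n(k@v_n)$. Taking $n$ large gives $k\in PN$. Hence only finitely many $k$ need to be tried.

For $B'=B$, the same test computes the multiplication table of $Z(B)$.
\end{proof}

Condition~\eqref{eq:dual} is used only to guarantee that Step~(3) halts. Whenever the algorithm halts, its answer is correct.

\subsection{Conjugacy in the automorphism group of the tree}
\begin{algo}\label{algo:trees}
\textsc{Given} automata for faithful contracting bisets $B,B'$ of the same degree satisfying~\eqref{eq:dual},\\
\textsc{Decide} whether $G'$ and $G$ are conjugate by a tree isomorphism, \textsc{as follows:}
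\begin{enumerate}
\item Find a certificate, and compute $R$ as in Theorem~\ref{thm:trees}.
\item For each $k\le R$, list the conjugacies from $(B')^k$ to $B^k$ by Algorithm~\ref{algo:main}.
\item For each of them, compute the finite automaton of \S\ref{ss:towers}. Test whether each of its states induces a bijection $(X')^k\to X^k$ that preserves, for every $i\le k$, the relation of having the same last $i$ letters.
\item Return \texttt{yes} if some conjugacy passes the test, and \texttt{no} otherwise.
\end{enumerate}
\end{algo}
Step~(2) halts because $Q(B^k)=Q(B)$ and likewise for $B'$. Step~(3) tests exactly the extension property in Theorem~\ref{thm:trees}(2), and this property is unaffected by inner conjugacies. This proves Theorem~\ref{main:E}.

\section{Examples}
\subsection{The circle}
The biset of $z\mapsto z^D$ on the circle is $B=\Z$, with actions $h\cdot b\cdot g=Dh+b+g$, and $Q(B)=1$. Its self-conjugacies are the maps $b\mapsto\pm b+k$. The inner ones are the translations by multiples of $D-1$. So $Z(B)$ is dihedral of order $2(D-1)$, and centralizers in Theorem~\ref{main:A} need not be trivial.

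All $D$-adic translations commute with $G$ on the tree, and only countably many of them are finite-state. So the last claim of Theorem~\ref{main:E} needs its hypothesis on the centralizer.

\subsection{Tori}
For an expanding $2\times2$ integer matrix $L$, let $B_L=\Z^2$ with actions $h\cdot b\cdot g=Lh+b+g$. Its limit space is the torus. For $L=2I$ we have $Q(B_L)=2$, and $Z(B_L)$ contains $\operatorname{GL}_2(\Z)$. The finiteness in Theorem~\ref{main:A} therefore fails as soon as~\eqref{eq:dual} becomes an equality.

Let now $L'=\left(\begin{smallmatrix}2&2\\0&2\end{smallmatrix}\right)$. The limit space of $B_{L'}$ has visual metrics for every $\lambda\in(\frac12,1)$, of dimension $\log4/\log(1/\lambda)$. So $Q(B_{L'})=2$ as well. Since $(L')^n\Z^2=L^n\Z^2$ for all $n$, the two bisets define the same action of $\Z^2$ on a tree. Yet $L^k$ is scalar and $(L')^k$ is not, so no powers of the two bisets are conjugate. Thus the conclusion about iterates in Theorem~\ref{main:E} also fails in dimension $2$.

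\subsection{Rabbits}
Consider the centres of the two hyperbolic components attached to the main cardioid of the Mandelbrot set at rotation numbers $1/5$ and $2/5$. These polynomials have the same kneading sequence, so the bisets of their iterated monodromy groups are conjugate~\cite{BN}. Hence they are conjugate on their Julia sets.

No such conjugacy extends to the sphere: the five branches at the separating fixed point are rotated by $1/5$ in one case and by $2/5$ in the other. The relation decided in Corollary~\ref{main:C} is thus strictly coarser than Thurston equivalence, even when orientation reversal is allowed.

\end{document}
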